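\documentclass[11pt,leqno,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\oC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\app}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\begin{center}
{\LARGE\bf Random restrictions, subtensors, and approximation of polynomials

}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\small{\bf Abstract.}
Let $p$ be a complex tensor of fixed order, for instance a homogeneous polynomial, in any number of variables.
Let $X$ be the set of tensors of rank at most $r$, where the rank may be Waring rank, slice rank, partition rank, strength, or any other rank given by a formula in auxiliary tensors.
We prove that restricting $p$ to a Gaussian random subspace, of dimension polynomial in $r$ and $1/\varepsilon$, preserves the Hilbert distance from $p$ to $X$ up to a factor $1\pm\varepsilon$.

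The method also shows that each tensor of partition rank $r$, over any field, has a subtensor of size polynomial in $r$ with the \emph{same} partition rank, and similarly for the strength of complex polynomials.
A further application is a removal lemma for tensors, with a polynomial bound that is independent of the dimension.

}

\section{Random restrictions preserve the distance to low rank}

The starting point of this paper is a theorem of Schrijver \cite{S1} (cf.\ \cite{S2}), which strengthens work of Fernandez de la Vega, Kannan, Karpinski, and Vempala \cite{FKKV}: in suitable orthonormal coordinates, a homogeneous polynomial is concentrated on a bounded number of variables.
The error there is additive, it is measured in the operator norm, and the bound comes from compactness.
For graphs, two main uses of regularity are to read off global optima from small random samples (cf.\ \cite{AFKK,CS}) and to prove removal lemmas.
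We obtain both conclusions for polynomials and tensors, in the Hilbert norm and with polynomial bounds.

A \emph{tensor of order $e$ on $\oC^n$} is an $e$-linear form $t$ on $\oC^n$; for $e=0$ it is a scalar.
Its entries are $t_i$, for $i\in[n]^e$, and $\|t\|^2:=\sum_i|t_i|^2$.
For an $n\times k$ matrix $A$, the \emph{restriction} $t^A$ is the tensor on $\oC^k$ given by
\begin{equation}
t^A(w_1,\ldots,w_e):=t(Aw_1,\ldots,Aw_e).
\end{equation}
Symmetric tensors are identified with homogeneous polynomials.
Then $\|.\|$ is the Bombieri norm, and restriction is linear substitution.

Consider \emph{symbols} $x_1,\ldots,x_m$, each with a prescribed order.
A \emph{monomial of order $e$} is a product of symbols, with their positions filled by $v_1,\ldots,v_e$, such that each $v_h$ occurs exactly once.
An \emph{expression of order $e$} is a complex linear combination of such monomials.
An example is $x_1(v_3,v_1)x_2(v_2)-x_2(v_1)x_2(v_2)x_2(v_3)$.
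Substituting a list $q$ of tensors for the symbols of an expression $F$ gives a tensor $F(q)$, and $F(q^A)=F(q)^A$.

A \emph{class} $X$ of order $d$ consists of a set $X(n)$ of tensors of order $d$ on $\oC^n$, for each $n$.
Call $X$ \emph{$m$-generated} if there is a nonempty set ${\cal F}$ of expressions of order $d$, each in at most $m$ symbols, such that for each $n$,
\begin{equation}
X(n)=\text{the closure of }\{F(q)\mid F\in{\cal F},\ q\text{ a list of tensors on }\oC^n\}.
\end{equation}
No condition is put on ${\cal F}$; it may be infinite.
For $p$ on $\oC^n$, let $\dist(p,X)$ be the distance from $p$ to $X(n)$.
A \emph{Gaussian $n\times k$ matrix} has independent complex normal entries of mean $0$ and variance $1/k$.

\begin{theorem}\label{main}
For each $d\geq1$ there exists $C_d$ with the following property.
Let $m\geq 1$, $0<\varepsilon\leq1$, and $k\geq C_d(m/\varepsilon^3)^{d!}$.
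Let $X$ be an $m$-generated class of order $d$, let $p$ be a tensor of order $d$ on $\oC^n$, and let $G$ be a Gaussian $n\times k$ matrix.
Then with probability at least $1-\varepsilon$,
\begin{equation}\label{eq:main}
(1-\varepsilon)\dist(p,X)\leq\dist(p^G,X)\leq(1+\varepsilon)\dist(p,X).
\end{equation}
\end{theorem}

For matrix rank, results of this type are standard in sketching \cite{CW,CEMMP}.
Relative error sketching algorithms are also known for tensor rank and for tensor networks \cite{SWZ,MWZ}.
In those cases each unknown factor has only one index of size $n$, so the approximating tensor lives on a subspace of bounded dimension.
This fails for slice rank, partition rank, and strength.
For these, Draisma's Noetherianity theorem \cite{D} implies that \emph{membership} in $X$ is decided by restrictions of bounded dimension, but it gives no bound and no information on distances.

The proof interpolates between the sample and the whole space, in the manner of Guerra and Toninelli \cite{GT}.
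Fixing one argument of the tensor turns the problem into a linear regression, as in \cite{CW,SWZ}; compare also the shift operation of \cite{D}.
This regression has unboundedly many unknowns, but it is a problem of the same kind and of lower order.
So we can apply induction, once the statement is suitably generalized.

A \emph{system of order $d$ and size $\mu$} is a finite list $F=(F_\alpha)$ of expressions of order at most $d$, in at most $\mu$ symbols of order at most $d$.
Some of the symbols are called \emph{inputs}, the others \emph{unknowns}.
For a positive semidefinite Hermitian $n\times n$ matrix $M$ and tensors $t,u$ of order $e$, put
\begin{equation}
\langle t,u\rangle_M:=\sum_{i,j\in[n]^e}t_i\overline{u_j}\prod_{h=1}^eM_{i_h,j_h}.
\end{equation}
So $\|t^A\|=\|t\|_{AA^*}$.
Inner products of lists are sums over the members.
If the list $p$ is substituted for the inputs, define
\begin{equation}
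\opt_M(F,p):=\inf_q\|F(p,q)\|_M^2,\qquad \opt(F,p):=\opt_I(F,p),
\end{equation}
where $q$ ranges over all substitutions for the unknowns.
Then for each $n\times k$ matrix $A$:
\begin{equation}\label{eq:opt}
\opt(F,p^A)=\opt_{AA^*}(F,p).
\end{equation}
Here $\leq$ follows from $F(p,q)^A=F(p^A,q^A)$.
For $\geq$, let $A^+$ be the pseudo-inverse of $A$.
So $P:=A^+A$ is an orthogonal projection with $AP=A$.
Given $\hat q$ on $\oC^k$, put $q:=\hat q^{A^+}$.
Then $F(p,q)^A=F(p^A,\hat q)^P$, which has norm at most $\|F(p^A,\hat q)\|$.

\begin{lemma}\label{wick}
Let $t$ have order $e$ and let $G$ be a Gaussian $n\times k$ matrix.
If $k\geq e^2$, then $\big|\E\|t^G\|^2-\|t\|^2\big|\leq(e^2/k)\|t\|^2$.
If $k\geq4e^2$, then $\E(\|t^G\|^2-\|t\|^2)^2\leq(6e^2/k)\|t\|^4$.
\end{lemma}

\begin{proof}
By Wick's formula, $\E\|t^G\|^2=\sum_{\sigma\in S_e}k^{c(\sigma)-e}\langle t,\sigma t\rangle$, where $c(\sigma)$ is the number of cycles of $\sigma$ and $\sigma t$ arises from $t$ by permuting the positions.
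The identity permutation contributes $\|t\|^2$.
The other coefficients sum to $\prod_{j<e}(1+j/k)-1\leq e^2/k$.
This gives the first inequality.
The second follows by applying the first to both $t$ and $t\otimes t$.
\end{proof}

Call $k$ \emph{$(d,\mu,\varepsilon)$-good} if for each $n$ and each list $p$ of at most $\mu$ tensors of order at most $d$ on $\oC^n$, a Gaussian $n\times k$ matrix $G$ satisfies, with probability at least $1-\varepsilon$:
\begin{equation}
\opt(F,p^G)\geq(1-\varepsilon)\opt(F,p)\quad\text{for all systems $F$ of order $d$ and size $\mu$ with inputs $p$.}
\end{equation}

For a list $t$ of tensors and $v\in\oC^n$, let $t_v$ be the list of all tensors obtained from a member of $t$ by putting $v$ in one of its positions.
For an $n\times l$ matrix $B$, each entry of each member of $(p_v)^B$ is a linear form in $v$.
Let $\Pi(p,B)$ be the span of these forms.
If $p$ consists of $a$ tensors of order at most $d$, there are at most $adl^{d-1}$ of them.

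The following lemma is the main step.
It reduces the comparison of two optima to a comparison of two norms on spaces of bounded dimension.

\begin{lemma}\label{transfer}
Let $d\geq1$, $0<\gamma\leq1/10$, and $0<\lambda\leq1$.
Let $l\geq d^2/\gamma$ be $(d-1,(d+1)\mu,\gamma)$-good.
Let $p$ be a list of at most $\mu$ tensors of order at most $d$ on $\oC^n$.
Let $M_0$ be positive semidefinite, and put $M_s:=(1-s)M_0+sI$.
Suppose that for each $s\in(0,1]$, the matrix $B:=M_s^{1/2}G'$, with $G'$ Gaussian $n\times l$, satisfies with probability at least $1-\gamma$:
\begin{equation}\label{eq:embed}
\|\varphi\|^2_{M_0}\geq\lambda\|\varphi\|^2\quad\text{for all }\varphi\in\Pi(p,B).
\end{equation}
Put $\kappa:=\lambda(1-3\gamma)/(1+\gamma)$.
Then each system $F$ of order $d$ and size $\mu$ with inputs $p$ satisfies
\begin{equation}\label{eq:transfer}
\opt(F,p)\leq\exp\big(d(\kappa^{-1}-1)\big)\opt_{M_0}(F,p).
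\end{equation}
\end{lemma}

\begin{proof}
We can assume that, for some $\eta>0$, $F$ contains the expression $\eta x$ for each unknown $x$.
Indeed, adding these expressions does not decrease the left side of \eqref{eq:transfer}, while the right side tends to its original value as $\eta\to0$.

Define $\Phi(s,q):=\|F(p,q)\|^2_{M_s}$.
Choose $c>d(\kappa^{-1}-1)$ and $s_0\in(0,1)$.
For $s\in[s_0,1]$ we have $\Phi(s,q)\geq\eta^2s_0^d\|q\|^2$.
Hence $\exp(-cs)\Phi(s,q)$ attains a minimum over all $s\in[s_0,1]$ and all $q$.
Fix a minimizing pair $(s,q)$.
We can assume $\Phi(s,q)>0$, since otherwise $F(p,q)=0$ and \eqref{eq:transfer} is trivial.
We will show that $s=1$.
Then $\opt(F,p)\leq\exp(c)\Phi(s_0,q')$ for all $q'$, and \eqref{eq:transfer} follows by letting $s_0\downarrow0$ and $c\downarrow d(\kappa^{-1}-1)$.

Put $M:=M_s$ and $R:=F(p,q)$, and define the positive semidefinite Hermitian form
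\begin{equation}
D(v):=\|R_v\|_M^2\quad\text{for }v\in\oC^n.
\end{equation}
For any Hermitian form $D$, let $D[AA^*]$ be the sum of $D(a)$ over the columns $a$ of $A$.
This depends only on $AA^*$, and linearly so.
Directly from the definition of $\|.\|_M$,
\begin{equation}\label{eq:deriv}
\frac{\partial\Phi}{\partial s}(s,q)=D[I]-D[M_0],\qquad D[M]\leq d\,\Phi(s,q).
\end{equation}
(In $D[M]$, each $\|R_\alpha\|_M^2$ is counted once for each position of $R_\alpha$.)
We claim that
\begin{equation}\label{eq:claim}
D[M_0]\geq\kappa D[I].
\end{equation}
This implies $D[M]\geq\kappa D[I]$, and so by \eqref{eq:deriv},
\begin{equation}
\frac{\partial\Phi}{\partial s}(s,q)\leq(1-\kappa)D[I]\leq(\kappa^{-1}-1)D[M]<c\,\Phi(s,q).
\end{equation}
If $s<1$, a small increase of $s$ would therefore decrease $\exp(-cs)\Phi(s,q)$.
So $s=1$, and it remains to prove \eqref{eq:claim}.

\medskip\noindent
\emph{$D(v)$ is the optimum of a system of order $d-1$.}
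For each symbol $x$ and each position $h$ of $x$, introduce a new symbol, of order one less, standing for $x$ with $v$ put in position $h$.
Put $v$ in some position of some $F_\alpha$.
In each monomial, this replaces exactly one factor by a new symbol.
Let $F'$ be the list of all expressions obtained in this way.
Its unknowns are the new symbols that come from unknowns of $F$.
All other symbols are inputs, except that the old symbols of order $d$, which no longer occur, are dropped.
So $F'$ is a system of order $d-1$ and size $(d+1)\mu$.

Let $p'(v)$ be the list of inputs for $F'$ given by $p$, $q$, and $p_v$.
As $F'$ is linear in the new symbols,
\begin{equation}
F'(p'(v),y)=L'(p_v)+L(y),\qquad R_v=L'(p_v)+L(q_v),
\end{equation}
for linear maps $L,L'$ that depend on $p$ and $q$, but not on $v$.

Choose any $y$ and any linear form $\varphi$.
For each unknown $x_j$ of $F$, of order $e$ say, define
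\begin{equation}
\dot q_j(v_1,\ldots,v_e):=\sum_{h=1}^e\varphi(v_h)\,y_{j,h}(v_1,\ldots,v_{h-1},v_{h+1},\ldots,v_e).
\end{equation}
By the product rule, the derivative $\dot R_\alpha$ of $F_\alpha(p,q+\tau\dot q)$ at $\tau=0$ is given by the same formula, with $L(y)_{\alpha,h}$ in place of $y_{j,h}$.
Hence $\langle R,\dot R\rangle_M=\langle R_v,L(y)\rangle_M$ for $v:=M\overline{\varphi}$.
This is $0$, because $q$ minimizes $\Phi(s,.)$ and $\tau$ can be any complex number.
As $M$ is invertible, each $v$ arises from some $\varphi$.
So for each $v$, $R_v$ is $M$-orthogonal to the range of $L$.
That is,
\begin{equation}\label{eq:cavity}
D(v)=\opt_M(F',p'(v)).
\end{equation}

\medskip\noindent
\emph{Sampling this system.}
Let $B:=M^{1/2}G'$ be as in the lemma, and define $D_B(v):=\opt(F',p'(v)^B)$.
Substituting $(q_v)^B$ for the unknowns gives $D_B(v)\leq\|(R_v)^B\|^2$.
So by Lemma \ref{wick}, applied to $(R_v)^{M^{1/2}}$,
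\begin{equation}\label{eq:upper}
\E D_B(v)\leq(1+\gamma)D(v).
\end{equation}

Next apply the goodness of $l$ to the inputs $p'(v)^{M^{1/2}}$.
With \eqref{eq:opt} and \eqref{eq:cavity}, it gives for each fixed $v$ that $D_B(v)\geq(1-\gamma)D(v)$ with probability at least $1-\gamma$.
Hence, if $\chi$ is the indicator of the event \eqref{eq:embed},
\begin{equation}\label{eq:lower}
\E\big(\chi D_B(v)\big)\geq(1-2\gamma)(1-\gamma)D(v)\geq(1-3\gamma)D(v).
\end{equation}

Finally, $D_B(v)$ is the squared distance from a linear function of $(p_v)^B$ to a subspace that does not depend on $v$.
So $D_B(v)=\sum_i|\varphi_i(v)|^2$ for certain $\varphi_i\in\Pi(p,B)$.
Therefore $D_B[M_0]\geq\lambda\chi D_B[I]$.
Taking expectations, \eqref{eq:upper} and \eqref{eq:lower} give
$(1+\gamma)D[M_0]\geq\lambda(1-3\gamma)D[I]$, which is \eqref{eq:claim}.
\end{proof}

We use the following bound on singular values (\cite[Theorem II.13]{DS}).
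If $Z$ is a real $a\times b$ matrix with independent standard normal entries, $a\geq b$, and $\tau>0$, then with probability at least $1-\exp(-\tau^2/2)$ one has $\|Zz\|\geq(\sqrt a-\sqrt b-\tau)\|z\|$ for all $z$.

\begin{lemma}\label{good}
For each $d\geq1$ there exists $K_d$ such that, for $\mu\geq1$ and $0<\varepsilon\leq1$, each $k\geq K_d(\mu/\varepsilon^3)^{d!}$ is $(d,\mu,\varepsilon)$-good.
\end{lemma}

\begin{proof}
For order $0$ each $k$ is good, since restriction does not affect scalars.
Let $d\geq1$ and $\gamma:=\varepsilon/(10d)$.
Let $l$ be the least $(d-1,(d+1)\mu,\gamma)$-good integer with $l\geq d^2/\gamma$, and put $N:=\mu d(2l)^{d-1}$.
We show that $k$ is good if
\begin{equation}\label{eq:k}
k\geq144N/\gamma^3+6l/\gamma.
\end{equation}
This suffices.
Indeed, for $d=1$ we have $l=O(1/\varepsilon)$ and $N=\mu$.
For $d\geq2$ we have $l\leq N$ and, by induction, $l=O_d((\mu/\varepsilon^3)^{(d-1)!})$; moreover $1+(d-1)(d-1)!\leq d!$.

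Let $G,H,G''$ be independent Gaussian matrices, of sizes $n\times k$, $k\times l$, and $n\times l$.
Put $M_0:=GG^*$.
Given $G$, the matrix
\begin{equation}
B_s:=\sqrt{1-s}\,GH+\sqrt s\,G''
\end{equation}
has the distribution of $M_s^{1/2}G'$.
For all $s$, $\Pi(p,B_s)$ is contained in $\Pi:=\Pi(p,[GH,G''])$, which has dimension at most $N$.

Condition on $H$, $GH$, and $G''$.
This fixes $\Pi$.
Let $U$ be a $k\times(k-l)$ matrix with orthonormal columns that are orthogonal to the columns of $H$.
The entries of $GU$ are still independent complex normal of variance $1/k$.
View $\Pi$ as a real space of dimension at most $2N$.
For the $k-l$ columns $g$ of $GU$, the maps $\varphi\mapsto\sqrt{2k}\,\mathrm{Re}\,\varphi(g)$ are independent standard normal functionals on it.
Apply the singular value bound with $\tau:=2\sqrt{\ln(1/\gamma)}$, and add the resulting inequalities for $\varphi$ and $i\varphi$.
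By \eqref{eq:k}, each of $l/k$, $\sqrt{2N/k}$, and $\tau/\sqrt k$ is at most $\gamma/6$.
So with probability at least $1-\gamma^2$, each $\varphi\in\Pi$ satisfies
\begin{equation}\label{eq:sv}
\|\varphi\|_{M_0}^2\geq\|\varphi^{GU}\|^2\geq\frac{(\sqrt{k-l}-\sqrt{2N}-\tau)^2}{k}\|\varphi\|^2\geq(1-\gamma)\|\varphi\|^2.
\end{equation}

By Markov's inequality, with probability at least $1-\gamma$ the matrix $G$ is such that, given $G$, this event fails with probability at most $\gamma$.
For such $G$, the condition of Lemma \ref{transfer} holds with $\lambda=1-\gamma$, for all $s$ simultaneously.
Then $\kappa\geq1-5\gamma$, so $\kappa^{-1}-1\leq10\gamma$.
Hence, by \eqref{eq:transfer} and \eqref{eq:opt}, $\opt(F,p^G)\geq\exp(-\varepsilon)\opt(F,p)$ for all $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $C_d$ so that $k\geq12d^2/\varepsilon^3$ and $k$ is $(d,m+1,\varepsilon/2)$-good.
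For $F\in{\cal F}$, consider the system consisting of the one expression $x_0-F(x_1,\ldots,x_m)$, with input $x_0$.
The infimum of the optima of these systems is the squared distance from the input to $X$.
So the first inequality in \eqref{eq:main} holds with probability at least $1-\varepsilon/2$.

Let $t$ be a point of $X(n)$ nearest to $p$.
Then $t^G\in X(k)$.
By Lemma \ref{wick} and Markov's inequality, $\|(p-t)^G\|\leq(1+\varepsilon)\|p-t\|$ except with probability $6d^2/(k\varepsilon^2)\leq\varepsilon/2$.
This gives the second inequality.
\end{proof}

Note that the first inequality in \eqref{eq:main} is obtained for all $m$-generated classes at once.

\section{Applications}

From now on $d\geq2$.
The \emph{strength} of a homogeneous polynomial is the least $r$ such that it equals $g_1h_1+\cdots+g_rh_r$, with all $g_j,h_j$ homogeneous of positive degree.
The \emph{partition rank} of a tensor is the least $r$ such that it is a sum of $r$ tensors of the form $z(v_h:h\in J)\,y(v_h:h\notin J)$, where $\emptyset\neq J\subsetneq[d]$ may vary from term to term.
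The \emph{slice rank} is defined in the same way, with one factor in each term having order $1$.

\app{1. Polynomial approximation.}
For a complex homogeneous polynomial $p$ of degree $d$, let $\sigma_r(p)$ be the infimum of $\|p-p'\|$ over all $p'$ of degree $d$ and strength at most $r$.
A product of two polynomials is the symmetrization of the product of two tensors.
So these $p'$ form, after closure, a $2r$-generated class, and Theorem \ref{main} gives:

\begin{theorem}
Let $r\geq1$, $0<\varepsilon\leq1$, and $k\geq C_d(2r/\varepsilon^3)^{d!}$.
Let $p$ be a complex homogeneous polynomial of degree $d$ in $n$ variables, and let $G$ be a Gaussian $n\times k$ matrix.
Then $|\sigma_r(p^G)-\sigma_r(p)|\leq\varepsilon\sigma_r(p)$ with probability at least $1-\varepsilon$.
\end{theorem}

So the error of best approximation, however small it is compared with $\|p\|$, is determined up to a factor $1\pm\varepsilon$ by $k^d$ linear measurements of $p$.
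The same holds for slice rank and partition rank ($m=2r$), for Waring rank ($m=r$), and for sums of $r$ products of linear forms, which is the rank used in \cite{S2} ($m=dr$).
The theorem gives the value of the error; it does not construct an approximating polynomial.

It is essential that $G$ is complex.
For real $G$ and $p=x_1^2+\cdots+x_n^2$ one has $\|p\|^2=n$, while $\E\|p^G\|^2\geq n^2/k$.
If $p$ is real, taking real parts turns a complex approximation of strength $r$ into a real one of strength at most $2r$, without increasing the error.

\app{2. Subtensors.}
A matrix of rank $r$ has an $r\times r$ submatrix of rank $r$.
Karam \cite{K} proved versions of this for tensors, in which part of the rank is lost.
Draisma and Karam \cite{DK} made the bounds polynomial for partition rank and strength: rank at least some polynomial in $r$ forces a subtensor of polynomial size and rank at least $r$.
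Versions without loss follow from Noetherianity (\cite{D,BDES}, and \cite{BDR} for finite fields), but these give no bound on the size.
We obtain polynomial size with no loss.
For $S\subseteq[n]$, let $p|S$ be the subtensor of $p$ with all indices in $S$.

\begin{theorem}\label{sub}
For each $d$ there exists $C'_d$ such that for each $m\geq1$ and each tensor $p$ of order $d$ on $\oC^n$, there is a set $S\subseteq[n]$ with $|S|\leq C'_dm^{d!}$ satisfying:\\
{\rm (i)} for each $m$-generated class $X$, if $p|S$ belongs to $X$, then so does $p$;\\
{\rm (ii)} for each expression $F$ in at most $m$ symbols, if $p|S=F(\hat q)$ for some $\hat q$, then $p=F(q)$ for some $q$.
\end{theorem}

\begin{proof}
We can assume $p\neq0$.
Put $\gamma:=1/10$ and $\mu:=m+1$.
By Lemma \ref{good}, there is an $l=O_d(m^{(d-1)!})$ as required in Lemma \ref{transfer}.

For an $n\times l$ matrix $B$, let $Z(B)$ be the matrix whose rows are the $dl^{d-1}$ linear forms that span $\Pi(p,B)$.
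Its entries are polynomials in $B$ of degree at most $d-1$.
Let $\rho$ be the maximum rank of $Z(B)$, and let $\Delta(B)$ be a $\rho\times\rho$ minor that is not identically zero.
Choose a monomial that occurs in $\Delta$.
Let $S$ consist of the column indices of the minor, together with the indices of those rows of $B$ that occur in the monomial.
Then $|S|\leq d\rho\leq d^2l^{d-1}=O_d(m^{d!})$.

Let $M_0$ be the orthogonal projection onto the coordinates in $S$, and put $B_s:=M_s^{1/2}G'$.
For each $s\in[0,1]$, the chosen monomial survives in $\Delta(B_s)$, so $\Delta(B_s)\neq0$ almost surely.
If $\Delta(B)\neq0$, then the $\rho$ rows of the minor form a basis of $\Pi(p,B)$, and no nonzero member of $\Pi(p,B)$ vanishes on the coordinates in $S$.
So
\begin{equation}
\lambda(B):=\min\{\|\varphi\|^2_{M_0}\mid\varphi\in\Pi(p,B),\ \|\varphi\|=1\}
\end{equation}
is positive and continuous on the open set where $\Delta\neq0$.
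Put $\lambda(B):=0$ elsewhere.

There is a $\lambda\in(0,1]$ such that $\Pr(\lambda(B_s)\geq\lambda)\geq1-\gamma$ for all $s\in[0,1]$.
Otherwise there is a convergent sequence $s_j\to s$ with $\Pr(\lambda(B_{s_j})<1/j)>\gamma$ for all $j$.
This contradicts the fact that almost surely $\lambda(B_{s_j})\to\lambda(B_s)>0$.

So Lemma \ref{transfer} and \eqref{eq:opt} give a finite $\Lambda$ such that
\begin{equation}\label{eq:sub}
\opt(F,p)\leq\Lambda\opt(F,p|S)
\end{equation}
for all systems $F$ of order $d$ and size $m+1$ with input $p$.
Taking the systems $x_0-F(x_1,\ldots,x_m)$ gives (i).
For (ii), apply \eqref{eq:sub} to the system $(x_0-F(x_1,\ldots,x_m),\eta x_1,\ldots,\eta x_m)$.
For each $\eta>0$ this yields a $q$ with
\begin{equation}
\|p-F(q)\|^2+\eta^2\|q\|^2\leq\eta^2(\Lambda\|\hat q\|^2+1).
\end{equation}
These $q$ are bounded, and any limit point as $\eta\to0$ satisfies $p=F(q)$.
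\end{proof}

So a complex homogeneous polynomial of strength $r$ keeps strength $r$ if all but $O_d(r^{d!})$ suitably chosen variables are set to $0$.
This follows from (ii), and (i) gives the same for border strength.
The two statements differ, as the set of polynomials of bounded strength need not be closed \cite{BBOV}.

The exponent in Theorem \ref{sub} cannot be less than $d-1$.
To see this, let $r\geq2$, and let $p:=\sum_Jy_J\prod_{i\in J}x_i$, where $J$ ranges over the subsets of $[r+d-2]$ of size $d-1$.
If any one $y_J$ is set to $0$, then $p$ becomes a sum of $r-1$ terms with a linear factor, namely with the factors $x_i$ for $i\notin J$.
But $p$ itself is not such a sum.
Otherwise it vanishes on a subspace of codimension $r-1$.
The torus acting by $x_i\mapsto t_ix_i$ and $y_J\mapsto t_0y_J/\prod_{i\in J}t_i$ preserves $p$ up to scaling, and it has distinct characters on the variables.
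So by Borel's fixed point theorem, the subspace can be taken to be a coordinate subspace (cf.\ \cite{ST}).
However, if $j<r$ of the $x_i$ are set to $0$, then $\binom{r+d-2-j}{d-1}\geq r-j$ of the $y_J$ must be set to $0$ as well.
Hence for $m=2(r-1)$, the set $S$ must contain all $\binom{r+d-2}{d-1}$ variables $y_J$.
We do not know where between $d-1$ and $d!$ the true exponent lies.

\app{3. Subtensors over arbitrary fields.}
For partition rank and slice rank, each position has its own index set.
Then no interpolation is needed, and the induction can be carried out over any field $K$.
Here a tensor on a set $J\subseteq[d]$ of positions is a multilinear form on $\prod_{h\in J}K^{n_h}$.
It is restricted by a list $A=(A_h)$ of matrices, one for each position.
Call $A$ \emph{generic over $K$} if all its entries are algebraically independent over $K$.

Given tensors $z_1,\ldots,z_m$ on sets $J_1,\ldots,J_m\subseteq[d]$, let $U(z)$ be the space of all sums $\sum_jz_jy_j$, with $y_j$ a tensor on $[d]\setminus J_j$.
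Membership in $U(z)$ is a linear problem, so it is not affected by field extensions.
Define $c_0:=0$ and $c_d:=(d-1)c_{d-1}+1$.
So $c_1,c_2,c_3,c_4=1,2,5,16$, and $c_d\leq d!$.

\begin{lemma}\label{generic}
Let $d\geq0$, let $t$ be a tensor on $[d]$, and let $t,z_1,\ldots,z_m$ be defined over $K$.
Let $A$ be generic over $K$, where each $A_h$ has $(m+1)^{c_d}$ columns.
If $t^A\in U(z^A)$, then $t\in U(z)$.
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial.
The restrictions can be undone one position at a time, each time with the entries of the other matrices adjoined to $K$.
So by symmetry we can assume that only position $d$ is restricted.

Take a solution $y_1,\ldots,y_m$ of the restricted problem, over $K':=K(A_d)$.
If $d\in J_j$, then $y_j$ does not involve position $d$.
So for any vector $v$ we can define the tensor
\begin{equation}
u(v):=t(.,v)-\sum_{j:\,d\in J_j}z_j(.,v)\,y_j
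\end{equation}
on $[d-1]$.
Let $z'$ be the list of those $z_j$ with $d\notin J_j$, and form $U(z')$ on $[d-1]$.
Then $u(v)\in U(z')$ for each column $v$ of $A_d$.
It suffices to prove this for each standard basis vector $v$, since that provides the remaining $y_j$ slice by slice.

Let $B=(B_1,\ldots,B_{d-1})$ be generic over $K'$, where each $B_h$ has $l:=(m+1)^{c_{d-1}}$ columns.
The entries of $t(.,v)^B$ and of the $z_j(.,v)^B$ with $d\in J_j$ are linear forms in $v$, defined over $K(B)$.
There are at most $(m+1)l^{d-1}=(m+1)^{c_d}$ of them.
As $A_d$ is generic over $K(B)$, its columns span the whole space modulo the common kernel of these forms.
The linear map $v\mapsto u(v)^B$ vanishes on this kernel.
So $u(v)^B\in U(z'^B)$ for all $v$.
By induction, applied over $K'$, we get $u(v)\in U(z')$ for each standard basis vector $v$.
\end{proof}

\begin{theorem}
Over any field, each tensor of order $d$ and partition rank at least $r\geq1$ has a subtensor with at most $r^{c_d-1}$ indices in each position and with partition rank at least $r$.
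The same holds for slice rank.
\end{theorem}

\begin{proof}
Let $t$ be the tensor.
It suffices to cut down the index set of position $d$, and then to repeat this for the other positions.
Let $B=(B_1,\ldots,B_{d-1})$ be generic over $K$, where each $B_h$ has $r^{c_{d-1}}$ columns.
The entries of $t(.,v)^B$ are $r^{c_d-1}$ linear forms in $v$.
Choose a set $S$ of at most that many standard basis vectors, spanning the whole space modulo the common kernel of these forms.

Suppose that $t$, restricted to $S$ in position $d$, equals $\sum_{j=1}^{r-1}z_jy_j$.
We can name the factors so that position $d$ belongs to $y_j$ for each $j$.
Form $U(z)$ on $[d-1]$.
Then $t(.,v)\in U(z)$ for $v\in S$, and hence $t(.,v)^B\in U(z^B)$ for all $v$.
By Lemma \ref{generic}, $t(.,v)\in U(z)$ for each standard basis vector $v$.
So $t=\sum_{j=1}^{r-1}z_jy_j'$, with the same partitions of the positions as before.
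This contradicts the assumption on the rank.
\end{proof}

For $d=2$ this gives the exact size $r$, and for $d=3$ it gives $r^4$.

\app{4. A removal lemma.}
We return to the complex numbers.
Call a class $X$ \emph{algebraic} if each $X(n)$ is nonempty and Zariski closed, and each restriction of a member of $X$ belongs to $X$.
We use the Noetherianity theorem of Draisma \cite{D} together with the unirationality theorem of Bik, Draisma, Eggermont, and Snowden \cite{BDES}, in the following form.
Each algebraic class is a finite union of algebraic classes $Y$ with this property: there exist an affine variety $W$, a finite direct sum $P$ of Schur functors of positive degree, and polynomial maps $W\times P((\oC^n)^*)\to Y(n)$ that commute with all restrictions and have Zariski dense image.

\begin{lemma}\label{alg}
Each algebraic class is $m$-generated for some $m$.
So Theorem \ref{main} applies to it.
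\end{lemma}

\begin{proof}
Each Schur functor is a direct summand of a tensor power.
So we can replace $P$ by a sum of $m$ tensor powers, for some $m$.
Fix $w\in W$.
By Schur--Weyl duality, the natural linear maps between two tensor powers are spanned by the permutations of the positions if the orders are equal, and are $0$ otherwise.
Applying this to the multihomogeneous components of the map at $w$ shows that this map is an expression in $m$ symbols.
The image of $W\times P((\oC^n)^*)$ is constructible, so its Zariski closure is its usual closure.
Hence each $Y$ is $m$-generated for some $m$, and so is a finite union of such classes.
\end{proof}

Let $f$ be a polynomial function of the tensors of order $d$ on $\oC^h$, with $f(0)=0$.
Call a tensor $p$ on $\oC^n$ \emph{$f$-free} if $f(p^A)=0$ for each $n\times h$ matrix $A$.
For Gaussian $G$, the number $\E|f(p^G)|^2$ is a unitary invariant of $p$, and it plays the role of a subgraph density.

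\begin{theorem}
For each such $f$ there exist $c,\theta>0$ with the following property.
For each $n$, if $p$ is a tensor on $\oC^n$ with $\|p\|\leq1$, at distance $\delta$ from the set of $f$-free tensors, then
\begin{equation}
\E|f(p^G)|^2\geq c\,\delta^{\theta},
\end{equation}
where $G$ is a Gaussian $n\times h$ matrix.
\end{theorem}

\begin{proof}
The $f$-free tensors form an algebraic class $X$.
By Lemma \ref{alg}, we can choose $k\geq\max\{h,4d^2\}$ such that Theorem \ref{main} holds for $X$ with $\varepsilon=1/4$.

Let $A$ be $\sqrt{k/h}$ times a uniformly random $k\times h$ matrix with orthonormal columns.
For tensors $t$ on $\oC^k$, define $g(t):=\E|f(t^A)|^2$.
This is a nonnegative real polynomial in $t$.
Its zero set is $X(k)$, because the unitary group is Zariski dense in the space of $k\times k$ matrices.
By {\L}ojasiewicz's inequality (\cite[Corollary 2.6.7]{BCR}), there exist $c',\theta>0$ such that $g(t)\geq c'\dist(t,X)^\theta$ whenever $\|t\|\leq2$.

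Let $H$ be a Gaussian $n\times k$ matrix, independent of $A$.
Then $HA$ is a Gaussian $n\times h$ matrix.
By Theorem \ref{main} and Lemma \ref{wick}, with probability at least $1/2$ we have both $\dist(p^H,X)\geq3\delta/4$ and $\|p^H\|\leq2$.
Hence $\E|f(p^G)|^2=\E g(p^H)\geq\frac12c'(3\delta/4)^\theta$.
\end{proof}

For homogeneous polynomials, apply this to $f$ composed with symmetrization; symmetrizing the $f$-free tensor does not increase its distance to $p$.
The values of $c$ and $\theta$ are not explicit, because $m$ in Lemma \ref{alg} is not.
Still, the bound is polynomial in $\delta$ for every $f$, whereas for graphs a polynomial bound fails already for triangles \cite{RS}.

\end{document}
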